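\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsfonts,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\s}{\vspace{2ex}}
\newcommand{\n}{\noindent}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oL}{\overline{\Lambda}}
\newcommand{\Z}{\mathcal{Z}}

\title{Almost sure large deviations and equilibrium states for incompressible stochastic flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\{\xi_t\}$ be an area preserving stochastic flow on a compact surface $M$. The moment Lyapunov exponent $\Lambda(p)$ governs the large deviations of the finite time Lyapunov exponent when the initial point is fixed and the noise varies. We fix the noise and let the initial point vary. Under a Lie algebra condition on the noise, and with no assumption of hyperbolicity, we prove that $\oL(p)=\lim t^{-1}\log\int_M\|D\xi_t\|^p\,dx$ exists almost surely, is continuously differentiable for $p\ge0$, and is strictly smaller than $\Lambda(p)$ for $p>0$. This gives the exact exponential rate for the area of the set of points which are stretched faster than the typical rate, for almost every realization of the noise. For every $p>0$ the value $\oL(p)$ is the maximum in a variational principle, and there is exactly one maximizing measure. In particular the flow has a unique measure of maximal entropy, and any given material line grows almost surely at the rate of the topological entropy.
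\end{abstract}

\s

\n Keywords: stochastic flow, moment Lyapunov exponent, quenched large deviations, equilibrium state, measure of maximal entropy.

\section{Introduction} \label{sec intro}

Let $M$ be a compact connected oriented Riemannian surface of area 1 without boundary, and consider the stochastic differential equation
\begin{equation} \label{x}
 dx_t=X_0(x_t)dt+\sum_{j=1}^mX_j(x_t)\circ dW^j_t ,
\end{equation}
where the $X_j$ are smooth divergence free vector fields and $W$ is a two-sided Brownian motion defined on Wiener space $(\Omega,\PP)$. The solutions form a flow of area preserving diffeomorphisms $\xi_{s,t}$, and we write $\xi_t=\xi_{0,t}$. The finite time Lyapunov exponent is
$$
 \lambda_t(x)=\frac1t\log\|D\xi_t(x)\| .
$$
For a fixed $x$ and a nondegenerate equation it converges almost surely to a constant $\lambda$. The probability of a deviation above $\lambda$ is determined by the moment Lyapunov exponent
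\begin{equation} \label{Lam}
 \Lambda(p)=\lim_{t\to\infty}\frac1t\log\E\,|D\xi_t v|^p ,
\end{equation}
where $v$ belongs to the unit tangent bundle $SM$. Baxendale and Stroock \cite{BS88} showed that $\Lambda(p)$ is a principal eigenvalue of a differential operator on $SM$, and Baxendale \cite{Bax25} has extended this theory to non-compact manifolds.

In a stirred fluid one sees a single realization of the flow and many initial points. The natural question is then the \emph{area} of the set $\{x:\lambda_t(x)>a\}$ for a typical fixed noise path. The corresponding generating function has no expectation in it:
\begin{equation} \label{oL}
 \oL(p)=\lim_{t\to\infty}\frac1t\log Z_t(p),\qquad Z_t(p)=\int_M\|D\xi_t(x)\|^p\,dx .
\end{equation}
In the language of disordered systems $\Lambda$ is annealed and $\oL$ is quenched; see Bec, Gaw\c{e}dzki and Horvai \cite{BGH} for this distinction in random flows. The spectral method for $\Lambda$ rests on the smoothing effect of the expectation, and it does not apply to $\oL$. With the noise frozen we are facing a smooth non-autonomous system which has no invariant cones, and in which curves fold repeatedly.

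This paper develops the quenched theory for $p>0$. We show that the limit \eqref{oL} exists, that it differs from $\Lambda(p)$, and that it has no corners. We deduce almost sure large deviation asymptotics for $\lambda_t$ above $\lambda$. We also prove that the quantity
$$
 \mbox{entropy}+(p-1)\times\mbox{Lyapunov exponent}
$$
has maximum $\oL(p)$ over all invariant measures of the flow, and that the maximizer is unique. The case $p=1$ gives a unique measure of maximal entropy.

Results of this kind are known for random maps which are expanding or hyperbolic; see Kifer and Liu \cite{KL} and Dragi\v{c}evi\'c, Froyland, Gonz\'alez-Tokman and Vaienti \cite{DFGV}. For stochastic flows the known quenched results concern typical points. They include the mixing and central limit theorems of Dolgopyat, Kaloshin and Koralov \cite{DKK}; see also DeWitt and Dolgopyat \cite{DD}, and Lian and Zhang \cite{LZ} on uniqueness of SRB measures. Volume growth was related to topological entropy by Yomdin \cite{Yom}, Newhouse \cite{New} and Kozlovski \cite{Koz}, and for random maps by Kifer and Yomdin \cite{KY}. For a single transitive $C^\infty$ surface diffeomorphism with positive entropy, uniqueness of the measure of maximal entropy is a theorem of Buzzi, Crovisier and Sarig \cite{BCS}. We know of no earlier quenched large deviation theorem of this range, or uniqueness theorem for these equilibrium states, for stochastic flows without hyperbolicity.

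The main step is to show that $\log Z_t(p)$ is additive in time up to an error which is \emph{bounded} in every $L^q(\PP)$. We write $Z_t(p)$ as a weighted count of the intersections between curves pushed forward from the past and curves pulled back from the future. We show that most of the weight lies on arcs of bounded geometry, and that with positive probability one step of the flow makes all such arcs cross each other. The estimate on the geometry of arcs is an integrated form of Yomdin's reparametrization idea, which Burguet \cite{Bur} has used to construct SRB measures. The passage from bounded errors to differentiability follows the ideas of Bowen \cite{Bow} and Heurteaux \cite{Heu} for quasi-multiplicative weights. No symbolic dynamics is used. The method needs dimension two and incompressibility, and we do not treat $p<0$ or deviations below $\lambda$.

Section \ref{sec ass} gives the assumption on the noise and Section \ref{sec results} states the results. Two examples appear in Section \ref{sec examples}. The proofs are in Sections \ref{sec exist proof}, \ref{sec ldp proof} and \ref{sec eq proof}.

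\section{Assumptions} \label{sec ass}

We embed $M$ isometrically in a Euclidean space, and extend maps on $M$ to a neighborhood by means of the nearest point projection. For a diffeomorphism $f$ let $\|f\|_r\ge1$ be the supremum on $M$ of its derivatives of orders $1,\ldots,r$, and let $\|Df\|=\max_x\|Df(x)\|$. If $f$ preserves area then $\|Df^{-1}(fx)\|=\|Df(x)\|\ge1$. The area form is written $u\wedge v$, and $\widehat v=v/|v|$.

\subsection{Spanning}

\n{\bf Assumption (S).} The closure in $C^\infty$ of the Lie algebra generated by $X_1,\ldots,X_m$ contains every Hamiltonian vector field on $M$.

\s

No condition is placed on the divergence free drift $X_0$. The inverse maps $\xi_{-t,0}^{-1}$ form the flow of an equation with vector fields $-X_j$, and this equation also satisfies {\bf(S)}.

The following diffeomorphisms will be used several times. An embedded circle $C\subset M$ has a collar with coordinates $(\vartheta,y)\in\R/\mathbb Z\times(-\e,\e)$ in which $C=\{y=0\}$ and the area form is $d\vartheta\wedge dy$. Choose a smooth function $\beta$ of compact support in $(-\e,\e)$ with $\int\beta=0$ and $\beta(y)=y$ near $0$. A \emph{twist} about $C$ is the map
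$$
 T_N(\vartheta,y)=(\vartheta+N\beta(y),y),
$$
extended by the identity. It is the time $N$ map of a Hamiltonian vector field. If $v$ is transverse to $C$ then $|DT_Nv'|\to\infty$ as $N\to\infty$, uniformly for $v'$ near $v$.

\subsection{Consequences}

\begin{lemma} \label{lem facts} Assume {\bf(S)} and let $t>0$. Write $v_t=D\xi_tv$ for $v\in SM$.

(i) For every $r$ the random variables $\sup_{0\le s\le t}\|\xi_s^{\pm1}\|_r$ have moments of all orders.

(ii) Let $\varphi_t$ be the flow of $X_0$ and let $g$ be a composition of twists. Then $\xi_t$ lies in any given $C^1$ neighborhood of $\varphi_t\circ g$ with positive probability.

(iii) For $p\ge0$ there is $C$ such that $\E[\|D\xi_t(x)\|^pF(\xi_tx)]\le C\int_MF\,dx$ for all $x\in M$ and all measurable $F\ge0$.

(iv) The function $\Lambda$ is convex and real analytic, with $\Lambda'(0)=\lambda$. There are smooth functions $\phi_p>0$ and $\chi$ on $SM$ such that
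$$
 \E\bigl[|v_t|^p\phi_p(\widehat v_t)\bigr]=e^{t\Lambda(p)}\phi_p(v),\qquad
 \E\bigl[\log|v_t|+\chi(\widehat v_t)\bigr]=\lambda t+\chi(v).
$$

(v) $\lambda>0$, and $\Lambda(p)<0$ for $-2<p<0$.
\end{lemma}

\n{\bf Proof.} Part (i) is standard, see Kunita \cite[Chapter 4]{Kun}. By the support theorem for flows \cite[Section 5.7]{Kun}, the support of the law of $\xi_t$ contains the flows obtained by replacing $W$ with a smooth control. Using large controls for a short initial time, we find that it contains $\varphi_t\circ g$ for every $g$ in the closed group generated by the flows of $X_1,\ldots,X_m$. By the Trotter and commutator formulas, the vector fields whose flows lie in this group form a closed Lie algebra. This proves (ii).

The lifts of Hamiltonian vector fields span every tangent space of $SM$, so the same is true for the Lie algebra generated by the lifts of $X_1,\ldots,X_m$. Hence $\{\widehat v_t\}$ satisfies the hypoellipticity and positivity assumptions of \cite{Bax25}, whose growth assumption is void on a compact manifold. The operator $F\mapsto\E[|v_t|^pF(\widehat v_t)]$ therefore has a smooth kernel \cite[Proposition 6.2]{Bax25}, which gives (iii). Part (iv) is contained in \cite[Theorems 3.2, 3.3, 3.5 and Section 8.2]{Bax25}; see also \cite{BS88}.

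A $2\times2$ matrix $A$ of determinant 1 satisfies $\int_{\mathbb S^1}|Av|^{-2}dv=2\pi$, so $\Lambda(-2)=\Lambda(0)=0$. If (v) failed, convexity would force $\Lambda=0$ on $[-2,0]$. By \cite[Theorem 3.7]{Bax25} the random variable $\log|v_t|$ would then be bounded, which contradicts (ii). \qed

\section{Statement of results} \label{sec results}

Section \ref{sec exist} concerns the existence of $\oL(p)$, Section \ref{sec ldp} its smoothness and the large deviation theorem, and Section \ref{sec eq} the invariant measures which carry the large deviations.

\subsection{The quenched moment Lyapunov exponent} \label{sec exist}

\begin{theorem} \label{thm exist} Assume {\bf(S)}.

(i) There is a non-random convex function $\oL:[0,\infty)\to\R$ such that almost surely \eqref{oL} holds for all $p\ge0$. For each $p>0$ we have $\sup_{t\ge0}|\E\log Z_t(p)-t\oL(p)|<\infty$.

(ii) Let $\gamma:[0,1]\to M$ be a non-constant smooth curve. Almost surely, for all $p>0$,
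$$
 \lim_{t\to\infty}\frac1t\log\int_0^1|(\xi_t\circ\gamma)'(s)|^p\,ds=\oL(p).
$$

(iii) For every $p>0$ we have $p\lambda<\oL(p)<\Lambda(p)$.
\end{theorem}

Thus averaging over the initial point is never equivalent, at the exponential level, to averaging over the noise.

\subsection{Differentiability and large deviations} \label{sec ldp}

\begin{theorem} \label{thm diff} Assume {\bf(S)}. Then $\oL$ is continuously differentiable on $[0,\infty)$ and $\oL'(0)=\lambda$.
\end{theorem}

Define
$$
 \lambda^*=\lim_{p\to\infty}\frac{\oL(p)}p,\qquad I(a)=\sup_{p\ge0}\bigl(pa-\oL(p)\bigr).
$$

\begin{theorem} \label{thm ldp} Assume {\bf(S)}. Then $\lambda<\lambda^*<\infty$, and almost surely the following statements hold.

(i) Whenever $\lambda\le a<\lambda^*$ and $a<b\le\infty$,
$$
 \lim_{t\to\infty}\frac1t\log\,\mathrm{area}\{x\in M:a<\lambda_t(x)<b\}=-I(a).
$$

(ii) $\max_x\lambda_t(x)\to\lambda^*$ as $t\to\infty$. In particular, for $a>\lambda^*$ the set $\{\lambda_t>a\}$ is empty for all large $t$.
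\end{theorem}

\begin{remark} By Theorem \ref{thm exist}(iii), $I(a)$ is strictly larger than the annealed rate $\sup_p(pa-\Lambda(p))$ for $\lambda<a<\lambda^*$. For these $a$ the mean area of $\{\lambda_t>a\}$ is due to exponentially rare noise paths.
\end{remark}

\subsection{Equilibrium states} \label{sec eq}

Let $\theta$ be the time 1 shift on $\Omega$ and put $\Theta(\omega,x)=(\theta\omega,\xi_1(\omega)x)$. An \emph{invariant measure} is a $\Theta$-invariant probability measure $\pi$ on $\Omega\times M$ with marginal $\PP$ on $\Omega$. Its conditional measures $\pi_\omega$ may depend on the whole noise path, future as well as past. Write $h(\pi)$ for its fiber entropy, that is, the entropy of $\Theta$ conditional on $\omega$, see \cite{KL}. Its Lyapunov exponent is
$$
 \lambda(\pi)=\lim_{n\to\infty}\frac1n\int\log\|D\xi_n(x)\|\,d\pi .
$$

\begin{theorem} \label{thm eq} Assume {\bf(S)} and let $p>0$. Then
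\begin{equation} \label{vp}
 \oL(p)=\max_\pi\bigl\{h(\pi)+(p-1)\lambda(\pi)\bigr\},
\end{equation}
and the maximum is attained by exactly one invariant measure $\pi_p$. It is ergodic. If $a=\oL'(p)$ then $\lambda(\pi_p)=a$ and $I(a)=a-h(\pi_p)$. Moreover $\pi_p$ is the weak limit of
\begin{equation} \label{pin}
 \pi^{(n)}=\frac1n\sum_{k=0}^{n-1}\Theta^k_*\Bigl(\PP(d\omega)\,\frac{\|D\xi_n(x)\|^p\,dx}{Z_n(p)}\Bigr).
\end{equation}
\end{theorem}

The fiber topological entropy $h_{top}$ is the supremum of $h(\pi)$, see \cite{Bog}, \cite{Kif01}. Taking $p=1$ in Theorems \ref{thm exist} and \ref{thm eq} gives the following.

\begin{corollary} \label{cor mme} Assume {\bf(S)}. The flow has a unique measure of maximal entropy, and
$$
 0<\lambda<h_{top}=\oL(1)<\Lambda(1).
$$
For each non-constant smooth curve $\gamma$, almost surely $t^{-1}\log\mathrm{length}(\xi_t\circ\gamma)\to h_{top}$.
\end{corollary}

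\section{Examples} \label{sec examples}

\subsection{A flow with four modes}

On the torus $(\R/2\pi\mathbb Z)^2$, with area normalized, consider
\begin{align*}
 dx_t&=\sin y_t\circ dW^1_t+\cos y_t\circ dW^2_t,\\
 dy_t&=\sin x_t\circ dW^3_t+\cos x_t\circ dW^4_t ,
\end{align*}
with or without an additional divergence free drift. The complexified stream functions are the Fourier modes $e_k$ with $k=(\pm1,0),(0,\pm1)$. The Poisson bracket of $e_k$ and $e_l$ is a non-zero multiple of $e_{k+l}$ when $k$ and $l$ are not parallel. Brackets therefore give all $e_{(i,1)}$, then all $e_{(i,j)}$ with $i\ne0$, and then all $e_{(0,j)}$ with $j\neq0$. So {\bf(S)} holds.

\subsection{Gradients of a passive scalar}

Let $u_t=u_0\circ\xi_t^{-1}$ with $u_0$ smooth and non-constant. Incompressibility gives $|\nabla u_t|(\xi_tx)=|D\xi_t(x)\nabla^\perp u_0(x)|$. The proof of Theorem \ref{thm exist}(ii) is written for families of curves, and we may apply it to the flow lines of $\nabla^\perp u_0$ in a flow box. Together with Theorem \ref{thm exist}(i) this shows that under {\bf(S)}, almost surely,
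$$
 \lim_{t\to\infty}\frac1t\log\int_M|\nabla u_t|^p\,dx=\oL(p)\qquad\mbox{for all }p>0 .
$$

\section{Proofs for Section \ref{sec exist}} \label{sec exist proof}

\subsection{Weighted families of curves} \label{sec weights}

Fix $0<p_1<p_2$ and put $\kappa=\min(p_1,1/2)$. By Lemma \ref{lem facts}(iv,v), applied to the flow and to its inverse, every sufficiently large even integer $\tau$ satisfies
\begin{equation} \label{tau}
 \sup_{v\in SM}\E\,|D\xi_\tau^{\pm1}v|^{-2\kappa}\le1/256 .
\end{equation}
Fix such a $\tau$, and write $f_n=\xi_{(n-1)\tau,n\tau}$ and $F_{k,n}=f_n\circ\cdots\circ f_{k+1}$. The $f_n$ are independent and identically distributed. Next fix an integer $r\ge2$ so large that
\begin{equation} \label{r}
 \E\,(2\|Df_1\|)^{2\kappa/r}\le4 .
\end{equation}

For the proof of uniqueness in Theorem \ref{thm eq} we need an additional weight. Let $\psi(\omega,x)$ be measurable, bounded by 1, $1$-Lipschitz in $x$, and dependent only on the noise increments in $[0,\tau]$. Let $\psi_j$ be its shift to the interval $[(j-1)\tau,j\tau]$, and define
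$$
 S_{k,n}(x)=\sum_{j=k+1}^n\psi_j(F_{k,j-1}x),\qquad Z_{k,n}=\int_M\|DF_{k,n}\|^pe^{zS_{k,n}}dx .
$$
All constants below are uniform for $p\in[p_1,p_2]$ and $|z|\le1/4$, and $A\asymp B$ means that $A/B$ lies between two positive constants.

By a \emph{family} we mean a measurable collection of smooth curves $\gamma_\alpha:[0,1]\to M$, indexed by a finite measure space, bounded in each $C^i$ norm, and not almost all constant. A single non-constant curve is a family. To define the \emph{standard family}, choose finitely many embedded squares $\Xi_i:[0,1]^2\to M$ which cover $M$, listing each of them a second time with its coordinates interchanged. Take $\alpha=(i,y)$ and $\gamma_\alpha(s)=\Xi_i(s,y)$, with Lebesgue measure in $y$.

Given a family, put $\gamma^+=F_{k,n}\circ\gamma_\alpha$ and
$$
 Y^+_{k,n}(\alpha,s)=\bigl(\log|(\gamma^+)'(s)|,\;S_{k,n}(\gamma_\alpha(s))\bigr).
$$
Backward objects are always defined with the standard family. Put $\gamma^-=F_{k,n}^{-1}\circ\gamma_\alpha$ and
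$$
 Y^-_{k,n}(\alpha,s)=\bigl(\log|(\gamma^-)'(s)|,\;S_{k,n}(\gamma^-(s))\bigr).
$$
Let $\Z^\pm_{k,n}$ be the measure $\exp\{(p,z)\cdot Y^\pm_{k,n}\}\,d\alpha\,ds$ and let $Z^\pm_{k,n}$ be its total mass. Since area is preserved,
\begin{equation} \label{compare}
 Z^+_{k,n}\asymp Z_{k,n}\asymp Z^-_{k,n}\qquad\mbox{for the standard family.}
\end{equation}
Adding the step $f_j$ at either end of the time interval changes $\log Z_{k,n}$ by at most
$$
 L_j=1+p_2\log\|Df_j\| .
$$
The same is true for $\log Z^+_{k,n}$ at the right end.

\subsection{Most of the weight lies on regular arcs}

We describe the forward case with $k=0$. Write $\gamma_n=F_{0,n}\circ\gamma_\alpha$ and $w_n=\exp\{zS_{0,n}\circ\gamma_\alpha\}$. Let $\sigma_n(s)$ be the smallest $\sigma\ge1$ such that on the interval $\{s'\in[0,1]:|s'-s|\le1/\sigma\}$ we have
\begin{equation} \label{sigma}
 |\gamma_n^{(i)}|\le\sigma^i\quad(1\le i\le r),\qquad|\gamma_j'|\le2^{-(n-j)/r}\sigma\quad(0\le j\le n).
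\end{equation}
Call this interval $J(s)$. The function $1/\sigma_n$ is $1$-Lipschitz. The second condition in \eqref{sigma} shows that $S_{0,n}\circ\gamma_\alpha$ varies by a bounded amount on $J(s)$, so $w_n$ varies there by a bounded factor.

We shall use the following observation. Suppose that for each $s\in A$ there is a set $J^*(s)\subset J(s)$ of measure at least $\delta/\sigma_n(s)$ on which $|\gamma_n'|\ge\delta\sigma_n(s)$, and that all these sets lie in $A^*$. Then
\begin{equation} \label{fubini}
 \int_A\sigma_n^pw_n\,ds\le C\delta^{-p-2}\int_{A^*}|\gamma_n'|^pw_n\,ds .
\end{equation}
Indeed $\sigma_n^pw_n(s)\le C\delta^{-p-1}\sigma_n(s)\int_{J^*(s)}|\gamma_n'|^pw_n\,ds'$. If $s'\in J^*(s)$ then $\sigma_n(s)\le|\gamma_n'(s')|/\delta$ and $|s-s'|\le1/|\gamma_n'(s')|$. So \eqref{fubini} follows by integrating first in $s$.

Define
$$
 N_n=\iint\sigma_n^pw_n\,d\alpha\,ds,\qquad V_n=\bigl(N_n/Z^+_{0,n}\bigr)^{\kappa/p}\ge1 .
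$$

\begin{lemma} \label{lem drift} There is $C_0\ge1$ such that $\E[V_{n+1}\mid f_1,\ldots,f_n]\le\frac14V_n+C_0$. In particular $\sup_n\E V_n<\infty$.
\end{lemma}

\n{\bf Proof.} Write $f=f_{n+1}$ and $b=(2\|Df\|)^{1/r}$. Fix $s$, and put $\sigma=\sigma_n(s)$ and $d=\sigma^{-1}\max_{J(s)}|\gamma_n'|\le1$. The interval $J(s)$ has length between $1/\sigma$ and $2/\sigma$. The Landau--Kolmogorov interpolation inequality gives $|\gamma_n^{(i)}|\le Cd^{1/r}\sigma^i$ on $J(s)$ for $1\le i<r$. By the chain rule, on $J(s)$,
$$
 |\gamma_{n+1}^{(i)}|\le C_1\|f\|_rd^{1/r}\sigma^i\quad(i<r),\qquad
 |\gamma_{n+1}^{(r)}|\le\bigl(\|Df\|+C_1\|f\|_rd^{1/r}\bigr)\sigma^r ,
$$
with $C_1\ge1$. Let $d_0=(C_1\|f\|_r)^{-r}$. If $d\le d_0$ these inequalities, together with $b\ge2^{1/r}$, give $\sigma_{n+1}(s)\le b\sigma$.

If $d>d_0$ we use the cruder bound $\sigma_{n+1}(s)\le C\|f\|_r\sigma$. In this case, since $|\gamma_n''|\le\sigma^2$, we have $|\gamma_n'|\ge d_0\sigma/2$ on a subinterval of $J(s)$ of length $d_0/(2\sigma)$. So \eqref{fubini} applies to these $s$ with $\delta=d_0/2$. Combining the two cases,
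\begin{equation} \label{LY}
 N_{n+1}\le e^{|z|}\bigl(b^pN_n+C\|f\|_r^CZ^+_{0,n}\bigr).
\end{equation}

Let $m_n$ be the law on $SM$ of the unit tangent vector of $\gamma_n$ under the probability measure $\Z^+_{0,n}/Z^+_{0,n}$. Then $Z^+_{0,n+1}\ge e^{-|z|}Z^+_{0,n}\int|Dfv|^pdm_n$. Jensen's inequality and $\kappa\le p$ now give
$$
 V_{n+1}\le2\bigl(b^\kappa V_n+C\|f\|_r^C\bigr)\int|Dfv|^{-\kappa}\,dm_n(v).
$$
The map $f$ is independent of $V_n$ and $m_n$. The result follows from the Cauchy--Schwarz inequality, \eqref{tau}, \eqref{r} and Lemma \ref{lem facts}(i). \qed

\s

The same definitions and the same proof apply to the backward curves, with the maps $f_n^{-1},f_{n-1}^{-1},\ldots$ used in turn. We write $V^\pm_{k,n}$ for the resulting quantities on a general time interval.

For $0<\eta<1$ call $(\alpha,s)$ \emph{$\eta$-regular} if $|\gamma_n'(s)|\ge\eta\sigma_n(s)$. From the definition of $N_n$,
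\begin{equation} \label{irreg}
 \Z^\pm_{k,n}(\mbox{not $\eta$-regular})\le\bigl(\eta\,(V^\pm_{k,n})^{1/\kappa}\bigr)^pZ^\pm_{k,n}.
\end{equation}
If $(\alpha,s)$ is $\eta$-regular, take an interval $J'(s)\subset J(s)$ of length $\eta/(2\sigma_n(s))$ containing $s$. On this interval $\eta\sigma_n(s)/2\le|\gamma_n'|\le\sigma_n(s)$. After an affine change of parameter, the restriction of $\gamma_n$ to $J'(s)$ belongs to the set ${\cal K}_\eta$ of arcs $\zeta:[0,1]\to M$ such that $\eta^2/4\le|\zeta'|\le1$ and $\zeta'$ is $1$-Lipschitz. This set is compact in the $C^1$ topology.

\subsection{A map which makes all regular arcs cross}

We say that two arcs \emph{cross} if they meet transversally at interior parameter values. This is an open condition in the $C^1$ topology.

\begin{lemma} \label{lem cross} For each $\eta$ there are $c>0$ and a set ${\cal G}_\eta$ of diffeomorphisms with $\PP(f_1\in{\cal G}_\eta)>0$ such that the following holds. If $f\in{\cal G}_\eta$ then $\|Df\|\le1/c$, and for all $\zeta_1,\zeta_2\in{\cal K}_\eta$ there are $s,t$ with
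$$
 f(\zeta_1(s))=\zeta_2(t),\qquad|Df\,\zeta_1'(s)\wedge\zeta_2'(t)|\ge c .
$$
\end{lemma}

\n{\bf Proof.} Let ${\cal K}={\cal K}_\eta\cup\varphi_\tau^{-1}{\cal K}_\eta$, a compact set of immersed arcs. We construct a composition $g$ of twists such that $g\circ\zeta_1$ crosses $\zeta_2$ for all $\zeta_1,\zeta_2\in{\cal K}$. By compactness and Lemma \ref{lem facts}(ii), a small $C^1$ neighborhood of $\varphi_\tau\circ g$ will then serve as ${\cal G}_\eta$.

Suppose first that all the arcs of a compact set cross a circle $C$. Each of them contains a graph $\vartheta=\vartheta(y)$ over a fixed interval $|y|\le\e$, with uniformly bounded slope. The twist $T_N$ adds $Ny$ to this function. So for large $N$ the image of any of these arcs crosses every one of them.

Take a geodesic triangulation of $M$ in which no two edges at a vertex are tangent, and whose triangles have smaller diameter than any arc in ${\cal K}$. An immersed $C^1$ arc in the 1-skeleton cannot pass through a vertex. Hence every arc in ${\cal K}$ meets an open triangle and also leaves it. Identify each open triangle with $\R^2$. The arc then crosses one of the circles centered at the origin. By compactness there are finitely many disjoint circles $C_1,\ldots,C_k$ such that every arc in ${\cal K}$ crosses one of them.

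Choose disjoint short segments, one crossing each $C_i$. Let $g_1$ be a product of strong twists about the $C_i$ with disjoint supports. By the previous argument every arc in $g_1{\cal K}$ crosses one of the segments. Finally take a single embedded circle containing all the segments, and let $g_2$ be a strong twist about it. Then $g=g_1^{-1}g_2g_1$ has the required property. \qed

\subsection{Gluing the past to the future}

\begin{lemma} \label{lem glue} For each $\eta$ there are positive constants $c,C,D_0$ with the following property. Let $k\le l<n$ and $f_{l+1}\in{\cal G}_\eta$. Let $A$ and $B$ be measurable sets of $\eta$-regular points for $\Z^+_{k,l}$ and $\Z^-_{l+1,n}$ respectively. Then
\begin{equation} \label{glue1}
 Z^+_{k,n}\ge c\,\Z^+_{k,l}(A)\,\Z^-_{l+1,n}(B).
\end{equation}
If $Y^+_{k,l}(A)\subset H_1$ and $Y^-_{l+1,n}(B)\subset H_2$ for sets $H_1,H_2\subset\R^2$, then for $D\ge D_0$
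\begin{equation} \label{glue2}
 \Z^+_{k,n}\bigl\{\mathrm{dist}(Y^+_{k,n},H_1+H_2)\le D\bigr\}\ge c\,\Z^+_{k,l}(A)\,\Z^-_{l+1,n}(B)-Ce^{-pD}Z^+_{k,n}.
\end{equation}
\end{lemma}

\n{\bf Proof.} Fix a forward index $\alpha$ and a backward index $\beta=(i,y)$. Write $\gamma^+=F_{k,l}\circ\gamma_\alpha$, $\gamma^-=F_{l+1,n}^{-1}\circ\gamma_\beta$ and $\Gamma=F_{k,n}\circ\gamma_\alpha$. Let $e_i$ be the first coordinate vector field of the square $\Xi_i$. Where $\Gamma(s')$ lies in this square, put
$$
 j_i(s')=|\Gamma'(s')\wedge e_i|,\qquad\widetilde Y_i(s')=\bigl(\log j_i(s'),\,S_{k,n}(\gamma_\alpha(s'))\bigr).
$$

Let $(\alpha,s)\in A$ and $(\beta,t)\in B$. Lemma \ref{lem cross} gives $s'\in J'(s)$ and $t'\in J'(t)$ with $\Gamma(s')=\gamma_\beta(t')$. Because $F_{l+1,n}$ preserves area,
$$
 j_i(s')=|Df_{l+1}(\gamma^+)'(s')\wedge(\gamma^-)'(t')|\asymp|(\gamma^+)'(s)|\,|(\gamma^-)'(t)| .
$$
The sums $S$ vary by bounded amounts on $J(s)$ and $J(t)$. Hence
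$$
 |\widetilde Y_i(s')-Y^+_{k,l}(\alpha,s)-Y^-_{l+1,n}(\beta,t)|\le D_1
$$
for a constant $D_1$. So $s'$ lies in the set $E_i$ on which $\mathrm{dist}(\widetilde Y_i,H_1+H_2)\le D_1$.

A given intersection $(s',t')$ can only arise from pairs with $|s-s'|\le1/|(\gamma^+)'(s')|$ and $|t-t'|\le1/|(\gamma^-)'(t')|$. These pairs form a set of measure at most $C/j_i(s')$. Therefore the contribution of $(\alpha,\beta)$ to $\Z^+_{k,l}(A)\Z^-_{l+1,n}(B)$ is at most
$$
 C\sum_{s'\in E_i:\;\Gamma(s')\in\gamma_\beta}j_i(s')^{p-1}e^{zS_{k,n}(\gamma_\alpha(s'))}.
$$
The second coordinate of $\Xi_i^{-1}\circ\Gamma$ has derivative of modulus comparable to $j_i$. Integrating over $y$ by the area formula, and then over $\alpha$, gives
$$
 \Z^+_{k,l}(A)\,\Z^-_{l+1,n}(B)\le C\sum_i\iint_{E_i}j_i^p\,e^{zS_{k,n}}\,ds'\,d\alpha .
$$
Since $j_i\le C|\Gamma'|$, this proves \eqref{glue1}. The region where $j_i<e^{D_1-D}|\Gamma'|$ contributes at most $Ce^{-pD}Z^+_{k,n}$ to the right side. On the rest of $E_i$ we have $|Y^+_{k,n}-\widetilde Y_i|\le D-D_1$ once $D$ is large enough. This proves \eqref{glue2}. \qed

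\begin{proposition} \label{prop add} For every family and every $q<\infty$ there is $C$ such that
$$
 \E\,\bigl|\log Z^+_{k,n}-\log Z^+_{k,l}-\log Z_{l,n}\bigr|^q\le C\qquad\mbox{for all }k\le l\le n .
$$
\end{proposition}

\n{\bf Proof.} We may take $l<n$. Call the difference $\Delta$. Submultiplicativity of the norm and Lemma \ref{lem facts}(iii) give
\begin{equation} \label{upper}
 \E\bigl[Z^+_{k,n}\,\big|\,\mbox{the noise outside step }l+1\bigr]\le C\,Z^+_{k,l}\,Z_{l+1,n}.
\end{equation}
Thus $\E\,e^{\Delta-L_{l+1}}\le C$, and the positive part of $\Delta$ has bounded moments.

For the negative part put $K=204C_0$, where $C_0$ serves in Lemma \ref{lem drift} for both directions of time. By \eqref{irreg} we can fix $\eta$ so that at least half the weight is $\eta$-regular whenever $V^\pm\le K$. For $l\le j<n$ let $a_j$, $g_j$ and $b_j$ be the indicators of the events
$$
 \{V^+_{k,j}\le K\},\qquad\{f_{j+1}\in{\cal G}_\eta\},\qquad\{V^-_{j+1,n}\le K\}.
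$$
Let $\nu$ be the first $j\ge l$ with $a_jg_jb_j=1$, and put $\nu=n$ if there is none. If $\nu<n$ then \eqref{glue1} and \eqref{compare} give $Z^+_{k,n}\ge cZ^+_{k,\nu}Z_{\nu+1,n}$. In either case
$$
 \Delta\ge-C-2\sum_{j=l+1}^{\nu+1}L_j .
$$
So it suffices to show that $\PP(\nu\ge l+T)\le Ce^{-cT}$ for $T\le n-l$.

Let $U_j=V^+_{k,j}+100C_0$. By Lemma \ref{lem drift} the conditional mean of $U_{j+1}$ is always at most $1.01\,U_j$, and it is at most $U_j/2$ when $a_j=0$. Hence $U_j\,1.01^{-(j-l)}\prod_{l\le i<j}2^{1-a_i}$ is a supermartingale, and its initial mean is bounded. With all sums taken over $l\le j<l+T$, it follows that
$$
 \PP\Bigl(\sum a_j\le2T/3\Bigr)\le C\,1.01^T2^{-T/3}.
$$
The same bound holds for $\sum b_j$, by running time backward. Let $g=\E g_j>0$. Then
\begin{align*}
 \sum a_jg_jb_j&\ge\sum(a_j+b_j-1)g_j\\
 &=g\sum(a_j+b_j-1)+\sum a_j(g_j-g)+\sum b_j(g_j-g)-\sum(g_j-g).
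\end{align*}
The first term is at least $gT/3$ outside an event of exponentially small probability. The other three are martingales with bounded increments, the one involving $b_j$ in reversed time. By Azuma's inequality each has modulus less than $gT/10$ outside an event of exponentially small probability. This proves the bound on $\nu$. \qed

\subsection{Proof of Theorem \ref{thm exist}}

Apply Proposition \ref{prop add} to the standard family and use \eqref{compare}. The sequence $\E\log Z_{0,n}$ is additive up to a bounded error. So there is a function $P(p,z)$, convex by H\"older's inequality, such that
\begin{equation} \label{mean}
 |\E\log Z_{0,n}-nP(p,z)|\le C .
\end{equation}
Cut $[0,n]$ into about $\sqrt n$ blocks of length about $\sqrt n$. Then $\log Z_{0,n}$ differs from the sum of the independent block terms by $O(\sqrt n)$ in $L^8$. Each block term is $O(\sqrt n)$ in $L^8$. By the Marcinkiewicz--Zygmund inequality, $\log Z_{0,n}-nP$ is $O(n^{3/4})$ in $L^8$. The Borel--Cantelli lemma gives
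\begin{equation} \label{as}
 n^{-1}\log Z_{0,n}\to P(p,z)\quad\mbox{almost surely.}
\end{equation}
Taking $l=k=0$ in Proposition \ref{prop add} gives the same limit for $Z^+_{0,n}$, for any family. Put $\oL(p)=P(p,0)/\tau$ and $\oL(0)=0$. Lemma \ref{lem facts}(i) controls the times between multiples of $\tau$. Convexity in $p$ gives convergence for all $p$ on a single event of probability 1. This proves (i) and (ii).

For (iii) take the standard family and $z=0$, and let $m_n$ be as in the proof of Lemma \ref{lem drift}. For a probability measure $m$ on $SM$ define
$$
 R(m,f)=e^{-\tau\Lambda(p)}\int|Dfv|^p\phi_p(\widehat{Dfv})\,dm\Big/\int\phi_p\,dm .
$$
Then $\E R(m,f_1)=1$ by Lemma \ref{lem facts}(iv). Twists about a circle transverse to a vector in the support of $m$ show, by Lemma \ref{lem facts}(ii), that $R(m,f_1)$ is unbounded. So $\E\log R(m,f_1)<0$. This expectation is continuous in $m$, and by compactness it is at most some $-c<0$. The quantity $e^{-n\tau\Lambda(p)}Z^+_{0,n}\int\phi_p\,dm_n$ is multiplied by $R(m_n,f_{n+1})$ at each step. Therefore $\oL(p)\le\Lambda(p)-c/\tau$.

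For the other inequality let $U(v)=\log|Df_1v|+\chi(\widehat{Df_1v})-\chi(v)$, so that $\E U(v)=\lambda\tau$. Define
$$
 G(m)=\E\Bigl[\log\int e^{pU}dm-p\int U\,dm\Bigr]\ge0 .
$$
Let $\widetilde m_n$ be the probability measure proportional to $e^{p\chi}m_n$. The increment of $\log(Z^+_{0,n}\int e^{p\chi}dm_n)$ has conditional mean $p\lambda\tau+G(\widetilde m_n)$. The function $G$ is continuous. It is positive unless $m$ is carried by one fiber of $SM$, as we see by using a strong twist supported near one of two distinct base points.

By Lemma \ref{lem drift} and \eqref{irreg} there is $\eta$ such that, for each $n$, with probability at least $1/2$ half of the weight is $\eta$-regular. There is $\rho>0$ such that every arc in ${\cal K}_\eta$ spends a fixed fraction of its parameter interval outside any given ball of radius $\rho$. On this event \eqref{fubini} shows that $\widetilde m_n$ gives mass at least $c$ to the part of $SM$ over the complement of any such ball. So $\widetilde m_n$ lies in a fixed compact set on which $G>0$. Therefore $\inf_n\E G(\widetilde m_n)>0$ and $\oL(p)>p\lambda$. \qed

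\section{Proofs for Section \ref{sec ldp}} \label{sec ldp proof}

\subsection{Absence of corners}

\begin{proposition} \label{prop diff} For $p_1<p<p_2$, both partial derivatives of $P$ exist at $(p,0)$.
\end{proposition}

\n{\bf Proof.} Fix one of the two coordinate directions. Let $\Psi(u)$ be the restriction of $P$ to the line through $(p,0)$ in that direction, with $u=0$ at $(p,0)$, and let $a_-\le a_+$ be the one-sided derivatives of $\Psi$ at $0$. In this proof $Y^\pm$ denotes the corresponding coordinate of the vector $Y^\pm$, and $G^\pm_{k,n}=\Z^\pm_{k,n}/Z^\pm_{k,n}$ is formed with the standard family at $(p,0)$. We show that the law of $Y^+_{0,n}/n$ under the averaged measure $\E G^+_{0,n}$ has, in the limit, an atom of fixed size at every point of $(a_-,a_+)$.

\s

\n\emph{Step 1.} There is $c_0>0$ such that, for either direction of time, either $a\in\{a_-,a_+\}$ and every $\e>0$,
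\begin{equation} \label{atom}
 \liminf_{n\to\infty}\E\,G^\pm_{0,n}\bigl(|Y^\pm_{0,n}/n-a|<\e\bigr)\ge c_0 .
\end{equation}
Write $G_n=G^\pm_{0,n}$. Let $X=Y^\pm_{0,n}/n-a_+$ if $a=a_+$, and $X=a_--Y^\pm_{0,n}/n$ if $a=a_-$. Fix $K>1/\e$. Use \eqref{compare} and \eqref{mean} at $u=0$ and at $u=K/n$ or $-K/n$ respectively. By convexity of $\Psi$, for large $n$,
\begin{equation} \label{Kn}
 \E\log\int e^{KX}dG_n\ge-C_2 ,
\end{equation}
where $C_2$ does not depend on $K$. On the other hand \eqref{as} shows that, for small $u>0$, $n^{-1}\log\int e^{unX}dG_n$ converges almost surely to a limit which is $o(u)$ as $u\to0$. By Chebyshev's inequality $\int_{X>1/K}e^{KX}dG_n\to0$ almost surely. So
$$
 \int e^{KX}dG_n\le e^{-K\e}+e\,G_n(|X|<\e)+o(1).
$$
Since $|X|\le C+Cn^{-1}\sum_{j\le n}L_j$, the logarithm of the left side is uniformly integrable. Thus \eqref{Kn} and Jensen's inequality give
$$
 e^{-C_2}\le e^{-K\e}+e\liminf_{n\to\infty}\E\,G_n(|X|<\e).
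$$
Letting $K\to\infty$ proves \eqref{atom} with $c_0=e^{-C_2-1}$.

\s

\n\emph{Step 2.} There is $c_1>0$ such that for every $x\in(0,1)$ and $\e>0$,
\begin{equation} \label{atom2}
 \liminf_{n\to\infty}\E\,G^+_{0,n}\bigl(|Y^+_{0,n}/n-xa_+-(1-x)a_-|<2\e\bigr)\ge c_1 .
\end{equation}
By Lemma \ref{lem drift} and \eqref{irreg} there is $\eta$, depending only on $c_0$, such that the points which are not $\eta$-regular have expected mass at most $c_0/3$ under every $G^\pm_{k,n}$. Let $l=\lfloor xn\rfloor$. Let $A$ be the set of forward $\eta$-regular points with $|Y^+_{0,l}/l-a_+|<\e$, and let $B$ be the set of backward $\eta$-regular points with $|Y^-_{l+1,n}/(n-l-1)-a_-|<\e$. By \eqref{atom}, for large $n$ each of the events
$$
 \{G^+_{0,l}(A)\ge c_0/4\},\qquad\{G^-_{l+1,n}(B)\ge c_0/4\}
$$
has probability at least $c_0/4$. These two events and $\{f_{l+1}\in{\cal G}_\eta\}$ are independent. So all three occur with probability at least some $c_2>0$ which does not depend on $x$ or $\e$.

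By \eqref{upper} and \eqref{compare} there is $C_3$ such that $Z^+_{0,n}\le C_3Z^+_{0,l}Z^-_{l+1,n}$ outside an event of probability $c_2/2$. Hence, with probability at least $c_2/2$, the right side of \eqref{glue2} is at least $(cc_0^2/(16C_3)-Ce^{-pD})Z^+_{0,n}$. Fixing a large $D$ and letting $n\to\infty$ proves \eqref{atom2}.

\s

If $a_-<a_+$, take more than $1/c_1$ distinct values of $x$, and take $\e$ so small that the corresponding sets in \eqref{atom2} are disjoint. Their total mass would exceed 1 for large $n$. Hence $a_-=a_+$. \qed

\subsection{Proofs of Theorems \ref{thm diff} and \ref{thm ldp}}

\n{\bf Proof of Theorem \ref{thm diff}.} Since $p_1$ and $p_2$ are arbitrary, Proposition \ref{prop diff} shows that $\oL$ is differentiable on $(0,\infty)$. Theorem \ref{thm exist}(iii) and $\Lambda'(0)=\lambda$ give the right derivative at $0$. A differentiable convex function is continuously differentiable. \qed

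\s

\n{\bf Proof of Theorem \ref{thm ldp}.} The function $\|D\xi_t(x)\|$ is at least half its maximum on a disc of radius $c/\|\xi_t\|_2$. So
$$
 Z_t(p)\le\|D\xi_t\|^p\le C\,2^p\|\xi_t\|_2^2\,Z_t(p).
$$
The chain rule gives $\|f\circ g\|_2\le C\|f\|_2\|g\|_2^2$. Hence $\limsup t^{-1}\log\|\xi_t\|_2$ is almost surely bounded by a constant. Dividing the logarithm of the displayed inequality by $pt$, and letting $t\to\infty$ and then $p\to\infty$, proves (ii) and shows that $\lambda^*<\infty$. Theorem \ref{thm exist}(iii) gives $\lambda^*>\lambda$.

Part (i) is now the G\"artner--Ellis argument, for a fixed $\omega$. The upper bound is Chebyshev's inequality. For the lower bound let $a<a'<\min(b,\lambda^*)$. By Theorem \ref{thm diff} we have $a'=\oL'(p)$ for some $p>0$. Differentiability at $p$ implies that $\lambda_t\to a'$ in probability under the measure $\|D\xi_t\|^pdx/Z_t(p)$. So the area in (i) is at least $\exp\{t(\oL(p)-pa')-o(t)\}=\exp\{-tI(a')-o(t)\}$. Finally let $a'\downarrow a$, and use the continuity of $I$ on $[\lambda,\lambda^*)$. \qed

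\section{Proofs for Section \ref{sec eq}} \label{sec eq proof}

We use the following standard facts about a random diffeomorphism, here $\Theta$ or one of its powers, for which $\log\|f^{\pm1}\|_2$ is integrable. Write $B_n(x,\delta)$ for the set of points whose orbits stay within $\delta$ of the orbit of $x$ at times $0,\ldots,n$.
\begin{itemize}
\item Entropy and exponent are averages over the ergodic decomposition, they are multiplied by $\tau$ when $\Theta$ is replaced by $\Theta^\tau$, and $h(\pi)\le\lambda(\pi)$ by Ruelle's inequality; see \cite{KL}.
\item For ergodic $\pi$ the Brin--Katok formula \cite{Zhu} gives, almost everywhere,
$$\lim_{\delta\to0}\liminf_{n\to\infty}-n^{-1}\log\pi_\omega(B_n(x,\delta))=h(\pi).$$
\item Let $\pi$ be ergodic with exponents $\pm\mu\ne0$ and let $\e>0$. Along almost every orbit there are Lyapunov charts of radius $1/\ell_n$, where $\ell_n\le\ell_0e^{\e n}$. The derivative of the $n$th chart is bounded by a constant and that of its inverse by $\ell_n$. In the charts the maps have derivatives within $\e$ of diagonal matrices whose entries have moduli $e^{\pm\mu}$. See \cite{LY88} and \cite[Chapter VI]{LQ}; the construction uses only the multiplicative ergodic theorem and the integrability above.
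\end{itemize}

\subsection{Upper bound and uniqueness}

\begin{lemma} \label{lem vp} Let $p_1<p<p_2$. For every invariant measure $\pi$ and all sufficiently small $|z|$,
\begin{equation} \label{vpz}
 \tau\bigl(h(\pi)+(p-1)\lambda(\pi)\bigr)+z\int\psi\,d\pi\le P(p,z).
\end{equation}
\end{lemma}

\n{\bf Proof.} It is enough to treat a measure $\pi$ which is ergodic for $\Theta^\tau$. Let $h$ and $\mu$ be its entropy and its exponent for this map. If $\mu=0$ then $h=0$. In this case \eqref{vpz} holds for $|z|\le P(p,0)/2$, because $P(p,0)>0$ and $P$ is $1$-Lipschitz in $z$.

Suppose $\mu>0$ and fix a small $\e>0$. By the Brin--Katok formula and the ergodic theorem there are $0<\delta<\e$ and a set $E$ of positive $\pi$-measure on which $\ell_0$ is bounded and, for all $n\ge n_0$,
$$
 \pi_\omega(B_n(x,2\delta))\le e^{-n(h-\e)},\qquad\Bigl|n^{-1}S_{0,n}(x)-\int\psi\,d\pi\Bigr|\le\e .
$$
Thus the section $E_\omega$ contains at least $\pi_\omega(E_\omega)e^{n(h-\e)}$ points $x$ for which the sets $B_n(x,\delta)$ are disjoint.

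For such a point consider, in each of its charts at times $0,\ldots,n$, the box $[-\rho,\rho]^2$ with $\rho=c\delta e^{-\e n}$. By the graph transform, each horizontal segment in the middle half of the first box contains a subsegment which stays in the boxes and whose final image has full width. Along it the derivative in the charts expands by $e^{n(\mu+O(\e))}$. Hence $B_n(x,\delta)$ contains a set of area at least $ce^{-n(\mu+O(\e))}$ on which $\|DF_{0,n}\|\ge ce^{n(\mu-O(\e))}$. The sum $S_{0,n}$ varies by at most $2n\delta$ on $B_n(x,\delta)$. Adding these contributions gives, with positive probability,
$$
 \liminf_{n\to\infty}\frac1n\log Z_{0,n}\ge h+(p-1)\mu+z\int\psi\,d\pi-O(\e).
$$
Now use \eqref{as} and let $\e\to0$. \qed

\s

Taking $z=0$ shows that $h(\pi)+(p-1)\lambda(\pi)\le\oL(p)$. Suppose that equality holds. Then \eqref{vpz} becomes $P(p,z)\ge P(p,0)+z\int\psi\,d\pi$ for small $z$ of either sign, and Proposition \ref{prop diff} gives
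$$
 \int\psi\,d\pi=\frac{\partial P}{\partial z}(p,0).
$$
So any two maximizing measures give the same integral to every admissible $\psi$. They therefore give the same joint law to $x$ and the noise on $[0,\tau]$. Applying $\Theta^{\tau/2}$, they give the same joint law to $x$ and the noise on $[-\tau/2,\tau/2]$. Since $\tau$ can be arbitrarily large, there is at most one maximizing measure.

\subsection{Existence}

From now on $B_n(x,\delta)$ refers to steps of unit length. The next lemma is Yomdin's estimate \cite{Yom} for curves; see also \cite{KY}.

\begin{lemma} \label{lem yom} For each $\e>0$ there are $\delta>0$ and $C$ such that for all $n$
$$
 \E\log\sup_x\int_{B_n(x,\delta)}\|D\xi_n(y)\|\,dy\le\e n+C .
$$
\end{lemma}

\n{\bf Proof.} Fix an integer $k\ge2$. Call a curve $\zeta:[0,1]\to M$ small if $|\zeta^{(i)}|\le\delta$ for $1\le i\le k$. For a small curve and a smooth map $f$ we have $|(f\circ\zeta)^{(k)}|\le C_k\delta(\|Df\|+\delta\|f\|_k)$. Cut $[0,1]$ into at most $C_k(\|Df\|+\delta\|f\|_k)^{1/k}$ equal pieces so that, after rescaling, the $k$th derivative is at most $\delta$. On each piece $f\circ\zeta$ is within $\delta$ of a polynomial of degree less than $k$, in the $C^k$ norm. This polynomial lies in a given ball of radius $2\delta$ on a union of at most $k$ intervals. On each of these, after rescaling, Markov's inequality for polynomials bounds its derivatives by $C_k\delta$. After one more subdivision, the part of $f\circ\zeta$ in a ball of radius $\delta$ is covered by at most $C_k(\|Df\|+\delta\|f\|_k)^{1/k}$ small curves.

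Iterate this with the maps $\xi_{(j-1)T,jT}$, for an integer $T$, starting from the curves of the standard family. The expected logarithm of the number of pieces grows, per unit time, by at most
$$
 \frac{\log C_k}T+\frac1{kT}\,\E\log\bigl(\|D\xi_T\|+\delta\|\xi_T\|_k\bigr).
$$
We have $\E\log\|D\xi_T\|\le CT$. So this rate is less than $\e$ if we choose first $k$ large, then $T$ large, and then $\delta$ small. Each final piece has length at most $\delta$, and integration over the family gives the result. \qed

\s

\n{\bf Proof of Theorem \ref{thm eq}.} Write $G_n=\|D\xi_n\|^pdx/Z_n(p)$ and $a=\oL'(p)$. The measures \eqref{pin} have marginal $\PP$. They therefore have limit points for the weak topology defined by test functions in $L^1(\Omega;C(M))$, and every limit point $\pi$ is invariant. We show that $\pi$ is maximizing.

The convex functions $n^{-1}\E\log Z_n(p)$ converge to the differentiable function $\oL$, so their derivatives converge:
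\begin{equation} \label{slope}
 \frac1n\,\E\int\log\|D\xi_n\|\,dG_n\to a .
\end{equation}

\n\emph{Entropy.} Given $\e$, take $\delta$ from Lemma \ref{lem yom}. Let ${\cal Q}$ be a finite partition of $M$ into sets of diameter less than $\delta$ whose boundaries are null for $\pi$, and put ${\cal Q}_n=\bigvee_{j=0}^n\xi_j^{-1}{\cal Q}$. Apply Jensen's inequality on each cell of ${\cal Q}_n$ to the density of $G_n$ with respect to $\|D\xi_n\|dx$. This shows that the entropy of ${\cal Q}_n$ under $G_n$ satisfies
$$
 H_{G_n}({\cal Q}_n)\ge\log Z_n(p)-(p-1)\int\log\|D\xi_n\|\,dG_n-\log\max_{Q\in{\cal Q}_n}\int_Q\|D\xi_n\|\,dx .
$$
Misiurewicz's argument, as used in the proof of the variational principle for random maps \cite{Bog}, \cite{Kif01}, gives $h(\pi)\ge\liminf n^{-1}\E H_{G_n}({\cal Q}_n)$. By \eqref{slope} and Lemma \ref{lem yom}, and since $\e$ is arbitrary,
\begin{equation} \label{ent}
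 h(\pi)\ge\oL(p)-(p-1)a .
\end{equation}

\n\emph{Exponent.} Submultiplicativity and \eqref{slope} give $k^{-1}\int\log\|D\xi_k\|\,d\pi\ge a$ for every $k$. So $\lambda(\pi)\ge a$.

For the reverse inequality fix $k$ and $0<\e<1$. For $0\le j\le k$, consider the time blocks $[j+i(k+1),\,j+i(k+1)+k]$, $i\ge0$, which lie in $[0,n]$. They are separated by gaps of length 1. Let $\Sigma_j(x)$ be the sum, over these blocks, of the logarithm of the norm of the derivative of the flow across the block, evaluated along the orbit of $x$. Jensen's inequality gives
$$
 \e\int\Sigma_j\,dG_n\le\log\int_M\|D\xi_n\|^pe^{\e\Sigma_j}dx-\log Z_n(p).
$$
Bound $\|D\xi_n\|$ by the product of the norms over the blocks, the gaps and the two end intervals. Then average over the noise in the gaps, starting with the last one, using Lemma \ref{lem facts}(iii). Each block contributes a factor $C$ times an independent copy of $Z_k(p+\e)$. Consequently
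$$
 \e\,\E\int\Sigma_j\,dG_n\le\frac n{k+1}\bigl(\E\log Z_k(p+\e)+C\bigr)-\E\log Z_n(p)+O_k(1).
$$
Average over $j$, divide by $n$, and let $n\to\infty$ along the subsequence defining $\pi$. This gives
$$
 \frac\e{k+1}\int\log\|D\xi_k\|\,d\pi\le\frac{\E\log Z_k(p+\e)+C}{k+1}-\oL(p).
$$
Letting $k\to\infty$ gives $\e\lambda(\pi)\le\oL(p+\e)-\oL(p)$. Letting $\e\to0$ gives $\lambda(\pi)\le a$.

Thus $\lambda(\pi)=a$, and \eqref{ent} shows that $\pi$ attains the maximum in \eqref{vp}. Since the maximizer is unique, it is ergodic and the whole sequence \eqref{pin} converges to it. Finally $I(a)=pa-\oL(p)=a-h(\pi_p)$. \qed

\end{document}
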